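\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bz}{\mathbf z}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bG}{\boldsymbol\Gamma}
\newcommand{\bet}{\boldsymbol\eta}
\DeclareMathOperator{\gap}{gap}

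\begin{document}

\title[Zeros of Epstein zeta functions off the critical line]{On the correlations and gaps of the zeros of Epstein zeta functions off the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E(s,Q)$ be the Epstein zeta function of a positive definite integral binary form with fundamental discriminant and class number greater than $1$. We determine unconditionally all the $n$-level correlations of its zeros at height $T$ and distance about $1/G$ from the critical line, in a range that contains $G=(\log T)^\theta$ for every $0<\theta<1$. The limit is conformally invariant, and the pair correlation is an explicit theta series. The zeros are strongly clustered. Their mean gap has order $\sqrt{\log G}/G$, most gaps are $O(1/G)$, and a random height lies in a gap of length $\exp(\tau\sqrt{\log G})/G$, where $\tau$ has an explicit limit law. The results also hold for other linear combinations of $L$-functions and for the $a$-points of $\zeta(s)$.
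\end{abstract}

\maketitle

\section{Introduction}

Let $D<0$ be a fundamental discriminant, and let $h_D$ and $w_D$ be the class number and the number of units of $\mathbb Q(\sqrt D)$. A character $\chi$ of the ideal class group has the Hecke $L$-function
$$L(s,\chi)=\prod_{\mathfrak p}\big(1-\chi(\mathfrak p)N\mathfrak p^{-s}\big)^{-1},\qquad \Re s>1 .$$
If $Q$ is a positive definite integral binary form of discriminant $D$, and $\mathfrak a_Q$ is an ideal in the corresponding class, then
\begin{equation}\label{epstein}
E(s,Q):=\sum_{(m,n)\ne(0,0)}Q(m,n)^{-s}=\frac{w_D}{h_D}\sum_\chi\overline{\chi(\mathfrak a_Q)}L(s,\chi).
\end{equation}
For $h_D>1$ this function violates the Riemann hypothesis. Davenport and Heilbronn \cite{DH} found zeros in $\Re s>1$, and Voronin \cite{V} found them in every strip inside $1/2<\Re s<1$. Lee \cite{Le1} and Gonek and Lee \cite{GL} counted the zeros in such a strip asymptotically. In the other direction, Bombieri and Hejhal \cite{BH} proved that almost all zeros lie on the critical line, assuming the Riemann hypothesis and a spacing hypothesis for each $L(s,\chi)$. Rezvyakova \cite{Re} obtained a positive proportion unconditionally.

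Most of the zeros off the line are close to it, and their study was begun by Selberg \cite{Se} and Hejhal \cite{He}. For a linear combination $F$ of $L$-functions, let $N_F(\sigma:T)$ count the zeros $\beta+i\gamma$ with $\beta>\sigma$ and $T<\gamma<2T$. Hejhal worked with two $L$-functions in the range
\begin{equation}\label{range}
(\log T)^\delta\le G\le\frac{\log T}{(\log\log T)^\kappa},
\end{equation}
where $\delta>0$ and $\kappa>1$ are fixed. He found the order of $N_F(1/2+1/G:T)$ for almost all coefficients, and conjectured that
\begin{equation}\label{hejhal}
N_F\Big(\frac12+\frac1G:T\Big)\sim K_0\frac{TG}{\sqrt{\log G}}
\end{equation}
with an explicit constant $K_0$. Lee \cite{Le2} derived \eqref{hejhal} for $G=(\log T)^\theta$, $0<\theta<1$, from a conjecture on the mean of $\log|F|$, and unconditionally for $h_D=2,3$ and $\theta<1/13$. Lamzouri and Lee \cite{LL} proved it for any number $J$ of $L$-functions when $\log\log T\le G\le(\log T)^\nu$ with $\nu\asymp1/J$. Ha and Lee \cite{HL} treated the analogous problem for the $a$-points of $\zeta(s)$.

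These results count the zeros. Our aim is to determine how they are placed relative to one another. For the zeros on the critical line this is the subject of the GUE conjecture. For the zeros counted in \eqref{hejhal} we know of no earlier result. We find all their correlations throughout \eqref{range}.

Let $J\ge2$, let $b_1,\dots,b_J$ be nonzero complex numbers, and put
$$F(s)=\sum_{j=1}^Jb_jL_j(s).$$
We impose the following conditions, which are close to those of \cite{LL}.
\begin{enumerate}
\item[(H1)] $\log L_j(s)=\sum_na_j(n)n^{-s}$ for $\Re s>1$, where $a_j$ is bounded and supported on prime powers.
\item[(H2)] $L_j$ is entire apart from a possible pole at $s=1$, and has polynomial growth in vertical strips.
\item[(H3)] There are $c,C>0$ such that $N_{L_j}(\sigma:T)\ll T^{1-c(\sigma-1/2)}(\log T)^C$ uniformly for $\sigma\ge1/2$.
\item[(H4)] There are constants $c_{jk}$ and $\xi_j\ge0$, with at most one $\xi_j$ equal to $0$, such that
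$$\sum_{p\le x}\frac{a_j(p)\overline{a_k(p)}}p=\delta_{jk}\xi_j\log\log x+c_{jk}+O\Big(\frac1{\log x}\Big).$$
\end{enumerate}
These conditions are known for $E(s,Q)$. In \eqref{epstein} we merge the terms $\chi$ and $\overline\chi$ and discard vanishing coefficients. At least two terms remain if $h_D>1$, because $\sum_\chi\chi(\mathfrak a_Q)\ne1$. The estimate (H3) holds with $C=1$ by \cite[Lemma 2]{Re}. The prime ideal theorem gives (H4), with $\xi_j=2$ for a real character and $\xi_j=1$ otherwise. The conditions also hold for combinations of distinct primitive Dirichlet $L$-functions, with $\xi_j=1$, and for $\zeta(s)-a$, $a\ne0$, with $L_2=1$ and $(\xi_1,\xi_2)=(1,0)$.

Let $\HH=\{w:\Re w>0\}$. We study the multiset
$$Z_t=\{G(\rho-\tfrac12-it):F(\rho)=0,\ \Re\rho>\tfrac12\}\subset\HH .$$
For a function $f$ on $\HH^n$ and a multiset $Z$, let $f(Z)$ be the sum of $f(w_1,\dots,w_n)$ over all $n$-tuples of distinct members of $Z$. A point of multiplicity $m$ counts as $m$ members.

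To describe the limit, take independent standard complex Gaussians $g_1,g_2,\dots$ and put
$$W(w)=\sum_{m\ge1}\frac{g_m}{\sqrt m}\Big(\frac{w-1}{w+1}\Big)^m,\qquad w\in\HH .$$
For $\xi>0$ and $v\in\C/2\pi i\mathbb Z$, let $Z_{\xi,v}$ be the multiset of zeros of $1-\exp(v+\sqrt\xi\,W(w))$. Define
$$\mathcal R_{n,\xi}(f)=\int_{\C/2\pi i\mathbb Z}\E f(Z_{\xi,v})\,dv,\qquad dv=\frac{d\Re v\,d\Im v}{2\pi}.$$
The covariance of $W'$ is $(w+\overline{w'})^{-2}$, a multiple of the Bergman kernel. So the law of $W$ modulo constants, and hence each measure $\mathcal R_{n,\xi}$, is invariant under all conformal automorphisms of $\HH$. Finally, let $\NN_1,\dots,\NN_J$ be independent centered real Gaussians with variances $\xi_j/2$, and put
$$\omega_{jk}=\frac{\Pb\big(\NN_j=\max_i\NN_i\ \big|\ \NN_j-\NN_k=0\big)}{\sqrt{\pi(\xi_j+\xi_k)}} .$$

\begin{theorem}\label{thm corr}
Assume {\rm(H1)--(H4)} and let $G=G(T)$ satisfy \eqref{range}. For every $n\ge1$ and every continuous compactly supported function $f$ on $\HH^n$,
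$$\lim_{T\to\infty}\frac{\sqrt{\log G}}T\int_T^{2T}f(Z_t)\,dt=\sum_{j<k}\omega_{jk}\,\mathcal R_{n,\xi_j+\xi_k}(f).$$
\end{theorem}

The limit depends neither on $G$ nor on the $b_j$. The normalization is the same for every $n$, whereas independent points of the same density would require $(\log G)^{n/2}$. A formula for every $\mathcal R_{n,\xi}$ is given in \eqref{kacrice}. We record the first two in terms of the invariant area $d\mu=dA(w)/(2\Re w)^2$.

\begin{theorem}\label{thm pair}
We have $\mathcal R_{1,\xi}=\frac\xi{2\pi}\mu$. The measure $\mathcal R_{2,\xi}$ has the density
$$\frac{\xi}{2\pi^2\ell}\sum_{m\in\mathbb Z}e^{-4\pi^2m^2/(\xi\ell)}\Big((\alpha+\lambda_m)^2+(\alpha-r^2)(\alpha-r^2+2\lambda_m)\Big)$$
with respect to $\mu\otimes\mu$, where
$$r=\Big|\frac{w_1-w_2}{w_1+\overline{w_2}}\Big|,\qquad\ell=-\log(1-r^2),\qquad\alpha=1-\frac{r^2}\ell,\qquad\lambda_m=\frac{4\pi^2m^2r^2}{\xi\ell^2}.$$
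\end{theorem}

As $r\to0$ the density is asymptotic to $\xi r^2/(4\pi^2)$, so nearby zeros repel. As $r\to1$ it decays only like $\ell^{-1/2}$. The count \eqref{hejhal} comes out as a by-product.

\begin{cor}\label{cor}
Under {\rm(H1)--(H4)}, formula \eqref{hejhal} holds uniformly in the range \eqref{range}, with $K_0=\frac1{8\pi}\sum_{j<k}(\xi_j+\xi_k)\omega_{jk}$. Almost all the zeros that it counts are simple.
\end{cor}

Gaussian integration by parts gives $K_0=\frac1{4\pi}\E\max_j\NN_j$, as in \cite{LL}. Now let $\gamma_1\le\gamma_2\le\cdots$ be the positive ordinates of the zeros with $\beta>1/2+1/G$. Their mean gap in $[T,2T]$ is asymptotic to $\sqrt{\log G}/(K_0G)$. Our last theorem shows that almost every gap is much shorter than the mean, while almost every height lies in a gap that is much longer. Write $\gap(t)=\gamma_{n+1}-\gamma_n$ for $\gamma_n\le t<\gamma_{n+1}$.

\begin{theorem}\label{thm gap}
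Assume {\rm(H1)--(H4)} and \eqref{range}.
\begin{enumerate}
\item[(i)] For fixed $x\ge2$ and large $T$, the proportion of $\gamma_n\in(T,2T)$ with $\gamma_{n+1}-\gamma_n>x/G$ is $O(x^{-1}\log x)$.
\item[(ii)] Suppose also that $\log(G^{-1}\log T)/\sqrt{\log\log T}\to\infty$. If $t$ is uniformly distributed on $[T,2T]$, then $\log(G\gap(t))/\sqrt{\log G}$ converges in law to
$$\tau=\max_j\min_{k\ne j}\frac{\NN_j-\NN_k}{\sqrt{\xi_j+\xi_k}} .$$
\end{enumerate}
\end{theorem}

Part (ii) covers $G=(\log T)^\theta$ for all $0<\theta<1$. If $J=2$, as happens for $h_D=2,3$, then $\tau$ has the density $2\pi^{-1/2}e^{-u^2}$ on $u>0$. Part (ii) also shows that, for any $\psi=\psi(T)\to\infty$ and almost all $t\in[T,2T]$, there is a zero off the critical line with
$$t<\gamma<t+\frac{\exp(\psi\sqrt{\log\log T})}{\log T}.$$
To see this, assume that $\psi$ grows slowly and take $G=\exp(-\frac12\psi\sqrt{\log\log T})\log T$.

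The principle that zeros off the line come from two terms $b_jL_j$ of comparable size is due to Bombieri, Hejhal and Selberg \cite{BH,He,Se}. This event has probability of order $1/\sqrt{\log G}$, so a central limit theorem is not enough. We use instead a coupling of the functions $\log L_j$ with Gaussian analytic functions on a growing region. It builds on the comparison of characteristic functions in \cite{LLR,LL} and on the Gaussian approximation of blocks of primes by Saksman and Webb \cite{SW}. The logarithmic correlations of $\log\zeta$ were established by Bourgade \cite{Bo}. We make no claim about zeros at distance $O(1/\log T)$ from the line, whose behaviour depends on the individual zeros of the $L_j$.

\section{Proof of Theorems \ref{thm corr}, \ref{thm pair} and \ref{thm gap}}

Throughout, $t$ is uniformly distributed on $[T,2T]$, and
$$\LL=\log G,\qquad s_t(w)=\tfrac12+it+w/G,\qquad d=J-1 .$$
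The letter $A$ denotes an arbitrarily large constant. Implied constants may depend on $F,A,\delta,\kappa$, and on any fixed exponent or compact set.

For $\bu\in\C^d$ we set $u_J=0$ and $\Phi(\bu)=\sum_{j\le J}b_je^{u_j}$. Let
$$\bU_t(w)=\big(\log L_j(s_t(w))-\log L_J(s_t(w))\big)_{j\le d},\qquad\ba(n)=\big(a_j(n)-a_J(n)\big)_{j\le d},$$
so that $(F/L_J)(s_t(w))=\Phi(\bU_t(w))$. By (H4),
\begin{equation}\label{soc}
\sum_{p\le x}\frac{\ba(p)\ba(p)^*}p=\Sigma\log\log x+\Sigma_0+O\Big(\frac1{\log x}\Big),\qquad\Sigma=(\delta_{jk}\xi_j+\xi_J)_{j,k\le d},
\end{equation}
where $\Sigma_0$ is constant. The matrix $\Sigma$ is positive definite, since at most one $\xi_j$ vanishes.

Let $R$ be a large integer with
\begin{equation}\label{R}
R^{100}\le G\le\frac{\log T}{R^{100}\log\log T},
\end{equation}
and put
$$h=R^{-10},\qquad\DD_R=\{w:1/R\le\Re w\le R,\ |\Im w|\le R\}.$$
In the range \eqref{range} we may take $R=R_0:=\lfloor\LL^{\min(1,\kappa-1)/200}\rfloor$. The first lemma is a standard consequence of (H3).

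\begin{lemma}\label{lem poly}
Assume \eqref{R}, with $R$ large in terms of $A$. Let $Y=T^{1/R}$ and
$$\Lambda_j(s)=\sum_{n\le Y^2}a_j(n)e^{-n/Y}n^{-s}.$$
With probability $1-O((\log T)^{-A})$ we have $L_j(s)\ne0$ and $\log L_j(s)=\Lambda_j(s)+O(1/\log T)$ for all $j$, whenever $\Re s\ge1/2+1/(2RG)$ and $|\Im s-t|\le1$.
\end{lemma}

\begin{prop}\label{prop coupling}
Assume \eqref{R}. One can realize on a single probability space the variable $t$, a standard complex Brownian motion $\bB$ in $\C^d$, and a random vector $\bS\in\C^d$ independent of $\bB$, so that the following holds with
$$\bG(w)=\Sigma^{1/2}\int_h^\infty e^{-uw}\frac{d\bB(u)}{\sqrt u},\qquad\bV(w)=\bS+\bG(w).$$
\begin{enumerate}
\item[(a)] With probability $1-O(R^{-A})$, no $L_j(s_t(w))$ vanishes on $\DD_R$, and $|\bU_t-\bV|\le1/R$ there.
\item[(b)] The law of $\bS$ is within $O(\LL^{-3/4})$, in total variation, of the centered complex Gaussian law with covariance $\log(hG)\Sigma$.
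\end{enumerate}
\end{prop}

In particular one term of $F$ dominates at most points, so $F$ is not identically zero. As a Dirichlet series it has no zeros in some right half-plane. By Jensen's formula it has $O(\log T)$ zeros with $\beta\ge1/2$ and $|\gamma-t|\le1$.

\begin{prop}\label{prop moments}
Assume \eqref{range}, and let $\KK\subset\HH$ be compact. Then $\E\,\#(Z_t\cap\KK)^n\ll\LL^{-1/2}$ for every $n\ge1$.
\end{prop}

For the gaps we need the size of the maximum of the Gaussian field on
$$\BB_x=\{w:1\le\Re w\le x,\ |\Im w|\le x\}.$$

\begin{lemma}\label{lem max}
Let $B$ be a standard complex Brownian motion and let $2\le x\le1/h$. Put $H(w)=\int_h^\infty e^{-uw}u^{-1/2}dB(u)$, and let $H^\flat$ be the same integral over $[h,1]$.
\begin{enumerate}
\item[(a)] $\E\sup_{w\in\BB_x}\exp\big(2\Re(H(w)-H(x))\big)\ll x^2$.
\item[(b)] Fix $0<a<b\le1$ and $\varepsilon>0$. With probability tending to $1$ as $x\to\infty$,
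$$\max_{ax\le y\le bx}\Re\big(H^\flat(2+iy)-H^\flat(x)\big)\ge(1-\varepsilon)\log x .$$
\end{enumerate}
\end{lemma}

These four statements are proved in \S\ref{sec proofs}. Note that $\Gamma_k-\Gamma_j$ has the law of $\sqrt{\xi_j+\xi_k}\,H$ for $j\ne k$, and that for $x>0$
\begin{equation}\label{frullani}
\int_0^\infty(e^{-uw}-e^{-ux})(e^{-u\overline{w'}}-e^{-ux})\frac{du}u=\log\frac{(w+x)(\overline{w'}+x)}{2x(w+\overline{w'})}.
\end{equation}
For $x=1$ this is the covariance of $W$. Hence $H-H(1)$ converges in law to $W$ as $h\to0$, locally uniformly. By subharmonicity, its supremum on a fixed compact set has all its moments bounded uniformly in $h$.

We shall use the following observation several times. If $\Phi(\bu)=0$, the two largest of the numbers $\Re u_j$ differ by $O(1)$. Let $w_0\in\KK\subset\DD_R$ and $\Omega=\sup_{\KK}|\bG-\bG(w_0)|$. On the event in Proposition \ref{prop coupling}(a), a point of $Z_t$ in $\KK$ forces the two largest $\Re V_j(w_0)$ to differ by at most $2\Omega+O(1)$. By part (b), $\Pb(\Re(S_j-S_k)\in I)\ll|I|\LL^{-1/2}$ for $j\ne k$ and every interval $I$ of length $|I|\ge1$. Conditioning on $\bB$, we obtain
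\begin{equation}\label{tie}
\Pb\big(Z_t\cap\KK\ne\emptyset,\ \Omega\ge m\big)\ll\LL^{-1/2}\,\E\big[(1+\Omega)\mathbf 1_{\Omega\ge m}\big]+R^{-A},
\end{equation}
uniformly in $\KK$ and $m\ge0$.

\begin{proof}[Proof of Theorem \ref{thm corr}]
We may assume that $f\ge0$. Choose a closed disc $\KK\subset\HH$ containing $1$ such that $f$ is supported in the interior of $\KK^n$. Let $\Theta(Z)=\min(f(Z),m)$. By Proposition \ref{prop moments},
$$\E\big(f(Z_t)-\Theta(Z_t)\big)\le m^{-1}\E f(Z_t)^2\ll m^{-1}\LL^{-1/2}.$$
It therefore suffices to prove the theorem with $\Theta$ in place of $f$ on both sides, and to let $m\to\infty$. This also shows that $\mathcal R_{n,\xi_j+\xi_k}(f)$ is finite.

Apply Proposition \ref{prop coupling} with $R=R_0$. The event in (a) fails with probability $o(\LL^{-1/2})$. By (b), we may change $\bS$ on an event of probability $o(\LL^{-1/2})$ so that it is exactly Gaussian and still independent of $\bB$. Such events are negligible, because $\Theta$ is bounded.

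Fix a large $M$. Let $\mathcal T_{jk}$ be the event that $\Re V_j(1)$ and $\Re V_k(1)$ are the two largest of the $\Re V_i(1)$ and differ by at most $M$. Outside all the $\mathcal T_{jk}$, a zero in $\KK$ requires $\Omega\ge M/2-O(1)$, where $w_0=1$. By \eqref{tie} this case contributes $O(M^{-1}\LL^{-1/2})$ to $\E\Theta(Z_t)$.

The variance of $\bG(1)$ is $O(\log\LL)$, so $|\bG(1)|\le\LL^{1/4}$ outside an event of probability $O(1/\LL)$. Condition on such a $\bB$. Then $\Re\bV(1)$ and $\Im\bV(1)$ are independent Gaussian vectors with means $o(\sqrt\LL)$ and covariance $(1+o(1))\LL\Sigma/2$. The matrix $\Sigma/2$ is the covariance of $(\NN_i-\NN_J)_{i\le d}$. From the Gaussian density we read off, uniformly in $\bB$, that
$$\Pb(\mathcal T_{jk}\mid\bB)\sim2M\omega_{jk}\LL^{-1/2}.$$
We also see that, conditionally on $\mathcal T_{jk}$, the variable $v=V_k(1)-V_j(1)$ becomes uniformly distributed on $\{|\Re v|\le M\}\subset\C/2\pi i\mathbb Z$, and $\Re(V_i(1)-V_j(1))\to-\infty$ in probability for $i\ne j,k$.

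By the uniformity, conditioning on $\mathcal T_{jk}$ changes the law of $\bB$ by $o(1)$, and $v$ is asymptotically independent of $\bB$. Thus, conditionally on $\mathcal T_{jk}$,
$$\frac F{b_jL_j}(s_t(w))\longrightarrow1+\frac{b_k}{b_j}\exp\big(v+\sqrt{\xi_j+\xi_k}\,W(w)\big)$$
in law, uniformly on $\KK$. The limit is almost surely nonconstant. By Hurwitz's theorem, the value of $\Theta$ on the zero set is continuous at such a function. Hence
$$\sqrt\LL\;\E\big[\Theta(Z_t)\mathbf 1_{\mathcal T_{jk}}\big]\longrightarrow\omega_{jk}\int_{|\Re v|\le M}\E\,\Theta\big(Z_{\xi_j+\xi_k,\,v+\log(-b_k/b_j)}\big)\,dv .$$
We sum over $j<k$ and let $M\to\infty$. Since $dv$ is translation invariant, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm pair}]
Fix $W$. For almost every $v$ all points of $Z_{\xi,v}$ are simple, and the substitution $v=-\sqrt\xi\,W(w)$ gives
$$\int\sum_{w\in Z_{\xi,v}}\phi(w,v)\,dv=\frac\xi{2\pi}\int_\HH\phi\big(w,-\sqrt\xi\,W(w)\big)|W'(w)|^2\,dA(w)$$
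for $\phi\ge0$. Since $\E|W'(w)|^2=(2\Re w)^{-2}$, this gives $\mathcal R_{1,\xi}$.

For $n\ge2$ we apply this identity to the first point $w_1$. The other points then solve $W(w)-W(w_1)\in2\pi i\xi^{-1/2}\mathbb Z$. For distinct $w_i$, the Gaussian vector $\Delta=(W(w_i)-W(w_1))_{2\le i\le n}$ has a density $p$. By the Kac--Rice formula with weights \cite[Theorem 6.4]{AW}, the density of $\mathcal R_{n,\xi}$ with respect to Lebesgue measure is
\begin{equation}\label{kacrice}
\frac\xi{2\pi}\sum_{\bz\in(2\pi i\xi^{-1/2}\mathbb Z)^{n-1}}p(\bz)\,\E\Big[\prod_{i=1}^n|W'(w_i)|^2\ \Big|\ \Delta=\bz\Big].
\end{equation}

Let $n=2$ and use the coordinate $z=(w-1)/(w+1)$, in which $d\mu=dA(z)/(1-|z|^2)^2$. By invariance we may take $z_1=0$ and $z_2=r$. Put $X_i=(1-|z_i|^2)\frac{dW}{dz}(z_i)$. The power series gives
$$\E|X_i|^2=1,\qquad\E X_1\overline{X_2}=1-r^2,\qquad\E X_i\overline\Delta=r,\qquad\E|\Delta|^2=\ell .$$
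Given $\Delta=2\pi im/\sqrt\xi$, the $X_i$ have a common mean of squared modulus $\lambda_m$, variance $\alpha$ and covariance $\alpha-r^2$. By Wick's formula the conditional mean of $|X_1X_2|^2$ is $(\alpha+\lambda_m)^2+(\alpha-r^2)^2+2(\alpha-r^2)\lambda_m$. Since $p(z)=(\pi\ell)^{-1}e^{-|z|^2/\ell}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In Theorem \ref{thm corr} take $n=1$, and let $f$ approximate the indicator of $1<\Re w\le2$, $0\le\Im w\le1$ from above and below. This gives
$$N_F\Big(\frac12+\frac1G:T\Big)-N_F\Big(\frac12+\frac2G:T\Big)\sim\frac{K_0}2\frac{TG}{\sqrt\LL}.$$
The formula is uniform, since $G(T)$ was arbitrary in \eqref{range}. Replace $\delta$ by $\delta/2$ and sum it over the values $G,G/2,G/4,\dots$ that are at least $\sqrt G$. The sum is asymptotic to the right side of \eqref{hejhal}.

The remaining zeros have $\beta>1/2+G^{-1/2}$. Put $\sigma_0=1/2+G^{-1/2}/2$. Littlewood's lemma gives
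$$\sum_{\beta>\sigma_0,\ T<\gamma<2T}(\beta-\sigma_0)\ll T+\int_T^{2T}\log^+|F(\sigma_0+it)|\,dt\ll T\log\log T .$$
Here we used Lemma \ref{lem poly}, the mean value theorem for $\Lambda_j$, and the bound $\log^+|F|\ll\log T$ on the exceptional set. So there are $O(T\sqrt G\log\log T)$ remaining zeros, and \eqref{hejhal} follows.

A multiple zero gives a pair on the diagonal of $\HH^2$, to which $\mathcal R_{2,\xi}$ gives no mass. So for fixed $M$ almost all zeros with $1<G(\beta-1/2)\le M$ are simple. By \eqref{hejhal} those with $G(\beta-1/2)>M$ form a proportion $O(1/M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gap}]
For $1\le x\le\sqrt G$, Corollary \ref{cor} with $G/x$ in place of $G$ gives
\begin{equation}\label{far}
\Pb\big(Z_t\text{ meets }\{\Re w>x,\ |\Im w|\le x\}\big)\ll\LL^{-1/2}.
\end{equation}

(i) Use \eqref{tie} with $R=R_0$, $\KK=\BB_x$, $w_0=x$ and $m=0$. Lemma \ref{lem max}(a), applied to $\pm B$ and $\pm iB$, and Jensen's inequality give $\E\Omega\ll\log x$. With \eqref{far}, this shows that $Z_t$ meets $\{\Re w>1,\ |\Im w|\le x\}$ with probability $O(\LL^{-1/2}\log x)$. It does so for every $t\in(\gamma_n,\gamma_n+x/G)$, and these intervals are disjoint when $\gamma_{n+1}-\gamma_n>x/G$. So the number of such gaps is $O(TG\LL^{-1/2}x^{-1}\log x)$, as required.

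(ii) Let $R$ be the largest integer satisfying \eqref{R}. Then $\log R/\sqrt\LL\to\infty$. Write $\bV=\bV^\flat+\bV^\sharp$, where $\bV^\sharp$ is the part of the integral $\bG$ with $u>1$. The two summands are independent.

Let $j$ be the index that maximizes $\Re V_j^\flat(2)$, and put
$$\tau^{(i)}=\frac{\Re\big(V^\flat_j(2)-V_i^\flat(2)\big)}{\sqrt{(\xi_i+\xi_j)\LL}},\qquad i\ne j .$$
Let $\tau_1=\tau^{(k)}$ be the least of these numbers and $\tau_2$ the next, with $\tau_2=\infty$ if $J=2$. The law of $\bV^\flat(2)$ is within $o(1)$ of a Gaussian with covariance $(\LL+O(1))\Sigma$. So $(\tau_1,\tau_2)$ converges in law to a pair $(\tau,\tau')$ with $0<\tau<\tau'$ almost surely.

Fix $\lambda,\varepsilon>0$ and put $x=\exp(\lambda\sqrt\LL)$, so that $\BB_x\subset\DD_R$ for large $T$. We claim that, outside an event of probability $o(1)$,
\begin{align}
\tau_1\ge\lambda+\varepsilon\quad&\Longrightarrow\quad G\gap(t)\ge2x,\label{claim1}\\
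\varepsilon\le\tau_1\le\lambda-\varepsilon,\quad\tau_2\ge\lambda+\varepsilon\quad&\Longrightarrow\quad G\gap(t)\le2x.\label{claim2}
\end{align}
Apply this for all multiples $\lambda$ of $\varepsilon$ up to $1/\varepsilon$. Then $\log(G\gap(t))/\sqrt\LL$ is within $2\varepsilon+o(1)$ of $\tau_1$ whenever $3\varepsilon\le\tau_1\le\min(1/\varepsilon,\tau_2)-3\varepsilon$. Letting $\varepsilon\to0$ proves (ii).

We now prove the claim, discarding events of probability $o(1)$ without comment. By \eqref{frullani}, each of $\bV(x)$, $\bV^\flat(x)$ and $\bV^\flat(2+iy)$, for a given $|y|\le x$, differs from $\bV^\flat(2)$ by a Gaussian of variance $O(\log x)$. These differences are $o(\sqrt\LL)$ in probability. Lemma \ref{lem max}(a), applied to each pair of indices, gives
$$\sup_{\BB_x}\Re(V_i-V_j)\le\big(\lambda-\tau^{(i)}+o(1)\big)\sqrt{(\xi_i+\xi_j)\LL}.$$
Hence $(L_i/L_j)(s_t(w))=o(1)$ on $\BB_x$ whenever $\tau^{(i)}\ge\lambda+\varepsilon$. If this holds for all $i\ne j$, then $Z_t$ misses $\BB_x$. With \eqref{far} we obtain \eqref{claim1}.

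Under the hypothesis of \eqref{claim2} it holds for all $i\ne j,k$. On $\BB_x$ we can therefore write
\begin{equation}\label{factor}
\frac F{b_jL_j}(s_t(w))=(1+o(1))(1-\phi(w)),\qquad\phi=\exp(g^\flat+g^\sharp+o(1)),
\end{equation}
where the terms $o(1)$ are holomorphic and
$$g^\flat=\log(-b_k/b_j)+V_k^\flat-V_j^\flat,\qquad g^\sharp=V_k^\sharp-V_j^\sharp .$$
Fix a large integer $n$, and consider for $1\le l\le n$ the segment of points $2+iy$ with $(2l-1)x/(4n)\le y\le2lx/(4n)$. Since $\tau_1\ge\varepsilon$, the function $\Re g^\flat$ is negative at its endpoints. Since $\tau_1\le\lambda-\varepsilon$, Lemma \ref{lem max}(b) shows that $\Re g^\flat$ is positive somewhere on it. Let $w_l$ be the lowest point of the segment at which $\Re g^\flat=0$.

By Landau's theorem there is an absolute constant $C_0$ with the following property. If a holomorphic function on a disc of radius $1$ omits $0$ and $1$, and has modulus at most $3$ at the center, then its derivative at the center has modulus at most $C_0$. Consider the event
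\begin{equation}\label{success}
|g^\sharp(w_l)|\le1,\qquad|(g^\flat+g^\sharp)'(w_l)|\ge3C_0+1 .
\end{equation}
It implies $1/3\le|\phi(w_l)|\le3$ and $|\phi'(w_l)|>C_0$. As $\phi$ omits $0$, it then takes the value $1$ in $|w-w_l|<1$. By \eqref{factor}, $Z_t$ has a point with $\Re w>1$ and $0<\Im w<x$.

Condition on $\bV^\flat$, which determines $j,k,g^\flat$ and the $w_l$. The pairs $(g^\sharp(w_l),(g^\sharp)'(w_l))$ have a nondegenerate centered Gaussian law that does not depend on $l$ or $T$. Since $\max(|z+z'|,|z-z'|)\ge|z'|$, symmetry shows that \eqref{success} has conditional probability at least
$$c_0=\tfrac12\,\Pb\big(|g^\sharp(2)|\le1,\ |(g^\sharp)'(2)|\ge3C_0+1\big)>0 .$$
The covariances between different pairs are multiples of integrals $\int_1^\infty u^{a-1}e^{-u(4+iy)}du$ with $a\in\{0,1,2\}$ and $|y|\ge x/(4n)$, and these are $O(n/x)$. So the joint law of the $n$ pairs tends to the product law in total variation. The probability that \eqref{success} fails for every $l$ is therefore at most $(1-c_0)^n+o(1)$.

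Since $n$ is arbitrary, a point with $\Re w>1$ and $0<\Im w<x$ exists outside an event of probability $o(1)$. The same argument gives one with $-x<\Im w<0$. This proves \eqref{claim2}.
\end{proof}

\section{Proof of the propositions and lemmas}\label{sec proofs}

We use the mean value theorem for Dirichlet polynomials, and its consequence
\begin{equation}\label{mvt}
\E\Big|\sum_{p\le y}c_pp^{-it}\Big|^{2k}\ll k!\Big(\sum_{p\le y}|c_p|^2\Big)^k\qquad(y^k\le T).
\end{equation}

\subsection{Proof of Lemma \ref{lem poly}}

By (H3) and \eqref{R}, the $L_j$ have $O(T(\log T)^{C-cR^{99}/8})$ zeros with $\beta>1/2+1/(8RG)$ and $T/2<\gamma<3T$. Discard all $t$ within $3(\log T)^2$ of the ordinate of such a zero. This removes an event of probability $O((\log T)^{-A})$.

For the other $t$, apply the Borel--Carath\'eodory theorem on discs centered on $\Re s=2$, with radii $3/2-1/(8RG)$ and $3/2-1/(4RG)$. By (H2) we get $\log L_j(s)\ll(\log T)^2$ for $\Re s\ge1/2+1/(4RG)$ and $|\Im s-t|\le2(\log T)^2$. For $s$ as in the lemma we have
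$$\sum_na_j(n)e^{-n/Y}n^{-s}=\frac1{2\pi i}\int_{(1)}\log L_j(s+z)\Gamma(z)Y^z\,dz ,$$
where $\Gamma(z)$ is the gamma function. Move the part $|\Im z|\le(\log T)^2$ of the contour to $\Re z=-1/(4RG)$. The residue at $0$ is $\log L_j(s)$. The new segment contributes
$$\ll(\log T)^3Y^{-1/(4RG)}\le(\log T)^{3-R^{98}/4}.$$
The rest of the contour and the terms $n>Y^2$ are negligible. \qed

\subsection{Proof of Proposition \ref{prop coupling}}

In proving (a) we may assume that $R$ is large in terms of $A$. Call an event \emph{likely} if its probability is $1-O(R^{-A})$. For holomorphic $E$ we have
$$\sup_{\DD_R}|E|^{2k}\ll R^2\int_{\DD_{2R}}|E|^{2k}\,dA .$$
So $\sup_{\DD_R}|E|\le R^{-2}$ is likely for a random holomorphic function $E$, provided that on $\DD_{2R}$
\begin{equation}\label{small}
\E|E(w)|^2\ll e^{-R}\qquad\text{or}\qquad\E|E(w)|^{2k}\ll_kR^{-17k}\ \text{ for each fixed }k .
\end{equation}

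\emph{Step 1. Blocks of primes.} Let $M=R^{12}$ and $y_m=e^{mhG}$. Put
$$\bP_0=\sum_{n\le y_1}\frac{\ba(n)}{n^{1/2+it}},\qquad\bP_m=\sum_{y_m<p\le y_{m+1}}\frac{\ba(p)}{p^{1/2+it}}\quad(1\le m<M).$$
By \eqref{R} we have $y_1\ge\exp(R^{90})$ and $y_M=e^{R^2G}\le Y^{1/4}$. We show that the estimate
\begin{equation}\label{step1}
\bU_t(w)=\sum_{0\le m<M}e^{-mhw}\bP_m+O(R^{-2})\qquad(w\in\DD_R)
\end{equation}
is likely.

Start from Lemma \ref{lem poly}. Removing the weight $e^{-n/Y}$ for $n\le y_M$ costs $O(Y^{-1/2})$. Removing the factor $n^{-w/G}$ for the proper prime powers $n\le y_1$ costs $O(RG^{-1}\log y_1)=O(R^{-9})$. The proper prime powers $n>y_1$ and the primes $p>y_M$ form a Dirichlet polynomial whose mean square on $\DD_{2R}$ is
$$\ll y_1^{-1/2}+\sum_{p>y_M}p^{-1-1/(RG)}\ll e^{-R}.$$
Finally, for $0\le m<M$ and $y_m<p\le y_{m+1}$ we replace $p^{-w/G}$ by $e^{-mhw}$. The error is a polynomial $\sum c_pp^{-it}$ with
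$$\sum|c_p|^2\ll R^2\sum_{p\le y_M}\frac1p\min\Big(h,\frac{\log p}G\Big)^2\ll R^2h^2\log R\ll R^{-17}.$$
By \eqref{mvt} it satisfies \eqref{small}. This proves \eqref{step1}.

\emph{Step 2. Characteristic functions.} Let the $X(p)$ be independent and uniform on the unit circle, with $X(p^k)=X(p)^k$, and let $\bB$ be independent of them. For $1\le m<M$ put $l_m=\log(1+1/m)$ and $C_m=\sum_{y_m<p\le y_{m+1}}\ba(p)\ba(p)^*/p$. Define the independent vectors
$$\bP_0'=\sum_{n\le y_1}\frac{\ba(n)X(n)}{\sqrt n},\qquad\bP_m'=\Big(\frac{C_m}{l_m}\Big)^{1/2}\int_{mh}^{(m+1)h}\frac{d\bB(u)}{\sqrt u}.$$
Thus $\bP'_m$ is Gaussian with covariance $C_m$. Regard $\bP=(\bP_m)$ and $\bP'=(\bP'_m)$ as vectors in $\mathbb R^N$, where $N=2dM$. We claim that
\begin{equation}\label{charfn}
\E e^{i\bz\cdot\bP}-\E e^{i\bz\cdot\bP'}\ll\exp(-R^{80}\LL)\qquad\text{for }\bz\in[-R^{17},R^{17}]^N .
\end{equation}

Write $\Pi=\bz\cdot\bP=\Re\sum_{n\le y_M}c_nn^{-it}$, where $c_n\ll R^{17}n^{-1/2}$ is supported on prime powers. Let $\Pi_X=\Re\sum c_nX(n)$ and $k=\lfloor R^{97}\log\log T\rfloor$. By \eqref{R}, $y_M^{4k}\le\sqrt T$. We have $\sum|c_n|\le y_M$, and $|\log(a/b)|\ge1/\max(a,b)$ for distinct positive integers $a,b$. Expanding the powers therefore gives
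$$\E\Pi^l=\E\Pi_X^l+O(T^{-1/2})\qquad(l\le2k).$$
The variable $\Pi_X$ is a sum over $p$ of independent centered terms of size $O(R^{17}p^{-1/2})$. By Hoeffding's inequality,
$$\frac{\E\Pi_X^{2k}}{(2k)!}\le\Big(\frac{O(R^{34}\LL)}k\Big)^k\le e^{-k}.$$
Taylor's formula now yields $\E e^{i\Pi}=\E e^{i\Pi_X}+O(e^{-k}+T^{-1/2})$.

For $p>y_1$ we have $\E\exp(i\Re(c_pX(p)))=\exp(-|c_p|^2/4)+O(|c_p|^4)$. Hence $\E e^{i\Pi_X}=\E e^{i\bz\cdot\bP'}+O(R^{68}/y_1)$. Since $\log y_1\ge R^{80}G^{1/10}$, we obtain \eqref{charfn}.

\emph{Step 3. The coupling.} Fix a real random variable $\eta$ with an even Schwartz density whose characteristic function vanishes outside $[-1,1]$. Let $\bet,\bet'\in\mathbb R^N$ have independent coordinates distributed as $R^{-17}\eta$. We take $\bet$ independent of $t$, and $\bet'$ independent of $(X,\bB)$.

By \eqref{charfn} and Fourier inversion, the densities of $\bP+\bet$ and $\bP'+\bet'$ differ by $O(R^{17N}\exp(-R^{80}\LL))$ everywhere. It is likely that $\bP'+\bet'$ lies in $[-R\LL,R\LL]^N$, and we have $(2R^{18}\LL)^N\le\exp(R^{13}\LL)$. So the two laws are at distance $O(R^{-A})$ in total variation. We can therefore realize $(t,\bet)$ and $(X,\bB,\bet')$ on one space so that $\bP+\bet=\bP'+\bet'$ is likely.

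Set $\bS=\bP'_0+\bet'_0$, which is independent of $\bB$. It is likely that all coordinates of $\bet$ and $\bet'$ are at most $R^{-16}$ in modulus, and then
$$\sum_{0\le m<M}e^{-mhw}\bP_m=\bS+\sum_{1\le m<M}e^{-mhw}\bP'_m+O(R^{-4}).$$
By \eqref{soc}, $C_m=l_m\Sigma+O(R^{-90})$. The inequality $\|C^{1/2}-C'^{1/2}\|\le\|C-C'\|^{1/2}$ for positive semidefinite matrices gives $C_m^{1/2}=(l_m\Sigma)^{1/2}+O(R^{-45})$. So the last sum differs from $\bG(w)$ by a Gaussian analytic function whose variance on $\DD_{2R}$ is
$$\ll MR^{-90}+R^2h^2\int_h^{R^2}\frac{du}u+\int_{R^2}^\infty e^{-u/R}\frac{du}u\ll R^{-17}.$$
This function satisfies \eqref{small}. Together with \eqref{step1}, this proves (a).

\emph{Step 4. The law of $\bS$.} For $\bz\in\C^d$ let $\varphi(\bz)=\E\exp(i\Re(\bz^*\bS))$. This is a product of one factor for each $p\le y_1$ and one factor from $\bet'_0$. The latter is $1+O(|\bz|^2)$, and it vanishes unless $|\bz|\ll R^{17}$. If $|\bz|\le c_1\sqrt p$, with $c_1>0$ small, the factor of $p$ is
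$$\exp\Big(-\frac{|\bz^*\ba(p)|^2}{4p}+O\Big(\frac{|\bz|^2+|\bz|^3}{p^{3/2}}\Big)\Big).$$
For $|\bz|\le c_1$ we deduce from \eqref{soc} that
$$\varphi(\bz)=\exp\big(-\tfrac14\log(hG)\,\bz^*\Sigma\bz+O(|\bz|^2)\big).$$
For $c_1\le|\bz|\ll R^{17}$ we keep only the primes $p>R^{40}$. Since $\log(hG)\ge0.9\LL$, they give $|\varphi(\bz)|\le\exp(-c_2\LL|\bz|^2)$ with $c_2>0$.

By Fourier inversion, the density of $\bS$ differs from the Gaussian density in (b) by $O(\LL^{-d-1})$. The Gaussian has mass $O(1/\LL)$ outside the ball of radius $\sqrt\LL\log\LL$ in $\C^d$. So the total variation distance is $O(\LL^{-1}(\log\LL)^{2d})$, which proves (b). \qed

\subsection{Proof of Proposition \ref{prop moments}}

To use Jensen's formula we need one point at which the terms of $F$ do not cancel too well. Let $\nu(\bu)=|\Phi(\bu)|/\max_{j\le J}|e^{u_j}|$. This is a Lipschitz function on $\C^d$.

\begin{lemma}\label{lem cancel}
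Assume \eqref{R} and fix an integer $r\ge1$. For all sufficiently small $\lambda>0$,
$$\Pb\big(\nu(\bV(l))\le\lambda\text{ for }l=1,\dots,r+1\big)\ll_r\lambda^r\LL^{-1/2}.$$
\end{lemma}

\begin{proof}
The functions $e^{-lu}$ are linearly independent on $[1,\infty)$. So the covariance of $(\bG(l))_{l\le r+1}$ is at least $c_3I$, where $c_3>0$ does not depend on $h$. In law we may therefore write $\bV(l)=\bS+\bG'_l+\bn_l$, where $\bS$, the family $(\bG_l')$ and $\bn_1,\dots,\bn_{r+1}$ are independent, and each $\bn_l$ is Gaussian with covariance $c_3I$.

If $\nu(\bu)\le\lambda$, the two largest $\Re u_j$ differ by $O(1)$. As in \eqref{tie}, the condition at $l=1$ thus has probability $O(\LL^{-1/2})$. Moreover $\nu(\bu)\le\lambda$ implies $\Phi(\bu)e^{-u_j}\ll\lambda$ for some $j\le d$. This confines $\Re u_j$ to an interval of length $O(\lambda)$ determined by the other coordinates. Hence $\Pb(\nu(\bu+\bn_l)\le\lambda)\ll\lambda$ uniformly in $\bu$. We apply this for $l=2,\dots,r+1$.
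\end{proof}

Put $N_t=\#(Z_t\cap\KK)$. It suffices to show, for every $A$, that
\begin{equation}\label{tail}
\Pb(N_t\ge m)\ll m^{-A}\LL^{-1/2}\qquad(m\ge1).
\end{equation}
Fix an integer $r\ge A$.

First take $R=R_0$. Let $\KK'\subset\HH$ be a closed disc whose interior contains $\KK$ and $1,\dots,r+1$, and let $\Omega=\sup_{\KK'}|\bG-\bG(1)|$. For bounded $m$, \eqref{tail} follows from \eqref{tie}. Let $m\le R$ be large. By \eqref{tie}, Proposition \ref{prop coupling} and Lemma \ref{lem cancel}, the following holds outside an event of probability $O(m^{-A}\LL^{-1/2})$. Either $N_t=0$, or else $|\bU_t-\bV|\le1/R$ on $\KK'$, $\Omega<m$, and $\nu(\bU_t(l))\ge1/m$ for some $l\le r+1$. In the second case
$$\sup_{\KK'}|\Phi(\bU_t)|\le e^{O(m)}|\Phi(\bU_t(l))| .$$
Map $\KK'$ conformally onto the unit disc, sending $l$ to $0$. Jensen's formula then gives $N_t\ll m$. This proves \eqref{tail} for $m\le R_0$. Since $A$ is arbitrary and $R_0$ is about a fixed power of $\LL$, monotonicity extends it to $m\le\LL^{200}$.

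For larger $m$ we look for the good point further from the critical line. Let $q$ be an integer with $\LL\le q\le G^{1/200}$. Condition \eqref{R} holds with $(G/q^{100},q)$ in place of $(G,R)$. By Proposition \ref{prop coupling} and Lemma \ref{lem cancel}, with probability $1-O(q^{-A})$ there is a point $w_0=lq^{100}$, $1\le l\le r+1$, such that
$$|F(s_t(w_0))|\ge q^{-1}\max_j|L_j(s_t(w_0))| .$$
Let $a_0=\min_\KK\Re w$, and let $\mathcal C$ be the disc $|w-w_0|\le w_0-a_0/2$. For large $T$ the concentric disc of radius $w_0-3a_0/4$ contains $\KK$.

Now use Lemma \ref{lem poly} with the original $G$ and $R=R_0$. It applies on $\mathcal C$, since $|\Im w|\ll\sqrt G$ there. By \eqref{mvt}, with the proper prime powers estimated trivially, $\E|\Lambda_j(s_t(w))|^{2k}\ll_k\LL^{2k}$ for $\Re w\ge0$. By subharmonicity, for each of the $r+1$ possible discs,
$$\Pb\Big(\sup_{w\in\mathcal C}|\Lambda_j(s_t(w))|>q^2\Big)\ll_kq^{200}(\LL/q^2)^{2k}\le q^{200-2k}.$$
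So with probability $1-O(q^{-A})$ we have $\log|F(s_t(w))|\le2q^2$ on $\mathcal C$ and $\log|F(s_t(w_0))|\ge-2q^2$. Jensen's formula gives $N_t\ll w_0q^2\ll q^{102}$.

Thus $\Pb(N_t\ge q^{103})\ll q^{-A}$. As $A$ is arbitrary, this gives \eqref{tail} for $\LL^{200}\le m\le\sqrt G$. Finally, $N_t\ll\log T\le G^{1/\delta}$ always holds, so monotonicity gives \eqref{tail} for all larger $m$. \qed

\subsection{Proof of Lemma \ref{lem max}}

(a) The function $\psi(w)=\exp(2\Re(H(w)-H(x)))$ is subharmonic. By \eqref{frullani},
$$\E\psi(w)=\exp\big(\E|H(w)-H(x)|^2\big)\le\frac{|w+x|^2}{4x\Re w}.$$
We bound $\psi(w)$ by its mean over the disc with center $w$ and radius $\Re w/2$. This gives
$$\E\sup_{\BB_x}\psi\ll\int_{-2x}^{2x}\int_{1/2}^{2x}\E\psi(u+iy)\,\frac{du\,dy}{u^2}\ll x\int_{1/2}^\infty\frac x{u^3}\,du\ll x^2 .$$

(b) We use the following case of a theorem of Ding, Roy and Zeitouni \cite[Theorem 1.2]{DRZ}. Let $\varphi_1,\dots,\varphi_N$ be centered jointly Gaussian variables with
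$$\E\varphi_l\varphi_{l'}=\log\frac N{1+|l-l'|}+O(1)$$
uniformly in $N,l,l'$. Then $\max_l\varphi_l/\log N\to\sqrt2$ in probability as $N\to\infty$.

Take $\varphi_l=\sqrt2\,\Re(H^\flat(2+il)-H^\flat(x))$ for the integers $l\in[ax,bx]$. The covariance is the real part of the integral in \eqref{frullani}, restricted to $[h,1]$, with $w=2+il$ and $w'=2+il'$. The ranges $u<h$ and $u>1$ contribute $O(x^2h^2+1)=O(1)$ to that integral. So the covariance is $\log(x/(1+|l-l'|))+O(1)$, and (b) follows. \qed

\end{document}
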